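\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\lag}{\mathcal{L}}
\newcommand{\leg}{\Lambda}
\newcommand{\dfn}[1]{\textbf{#1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Hamiltonian Monodromy of Exact Lagrangians]{Nontrivial Hamiltonian Monodromy of Exact Lagrangians via Difference Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A Hamiltonian diffeomorphism that preserves a closed exact Lagrangian submanifold acts trivially on its mod $2$ homology. It has been an open question whether its restriction to the Lagrangian must be homotopic to the identity. We show that it need not be. For every $n \geq 28$, there is a closed $3$-connected Lagrangian $L$ in a Weinstein manifold of dimension $2n$ with a Hamiltonian monodromy that acts nontrivially on $\pi_8(L)$. In higher dimensions, the action on homotopy groups can have any prime order. The examples come from a general theorem that realizes the suspension of any stably trivial diffeomorphism as a monodromy. The proof resembles, in reverse, the argument by which Sabloff and Traynor recover the homology of a Lagrangian filling from a difference function: the behavior of such a function at infinity controls only the stable homotopy type of its critical manifold, even in one-parameter families.
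\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

\subsection{Motivation and Questions}

Let $L$ be a closed Lagrangian submanifold of a symplectic manifold $(P,\omega)$ that is closed or convex at infinity. If a Hamiltonian diffeomorphism $\psi$ carries $L$ to itself, then $\psi|_L$ is called a \dfn{Hamiltonian monodromy} of $L$. When $L$ bounds disks of positive area, a monodromy may already be visible in homology. Yau \cite{yau} determined the possibilities for the Clifford and Chekanov tori in $\rr^4$, and Augustynowicz, Smith, and Wornbard \cite{asw} studied other monotone tori.

The picture changes when $\omega$ vanishes on $\pi_2(P,L)$, as it does for an exact Lagrangian. Hu, Lalonde, and Leclercq \cite{hll} proved that every monodromy then acts as the identity on $H_*(L;\zz_2)$. Porcelli \cite{porcelli} extended this, under orientation hypotheses, to generalized homology theories and to the free loop space of $L$. He deduced that the monodromy is homotopic to the identity when $L$ is a homotopy sphere and, under such hypotheses, when $L$ is a surface or is aspherical. For the zero section of a cotangent bundle, the same conclusion follows from projecting to the base, and there are further restrictions on the smooth isotopy class \cite{eks}. These results leave two questions.

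\begin{quote}
\textbf{Triviality of Monodromy:} Is every Hamiltonian monodromy of a closed exact Lagrangian homotopic to the identity?
\end{quote}

\begin{quote}
\textbf{Realization of Monodromy:} If not, which homotopy classes can occur?
\end{quote}

The first question is the one pursued in \cite{porcelli}, and to our knowledge all earlier results on it point toward a positive answer. We answer it in the negative, and we give a partial answer to the second.

\subsection{Main Results}

All Hamiltonian isotopies in this paper are compactly supported.

\begin{thm} \label{thm:main}
For every $n \geq 28$, there are a Weinstein manifold $P$ of dimension $2n$, a closed $3$-connected Lagrangian submanifold $L \subset P$, and a Hamiltonian diffeomorphism $\psi$ of $P$ with $\psi(L)=L$, such that $\psi|_L$ acts nontrivially on $\pi_8(L)$. In particular, $\psi|_L$ is not homotopic to the identity.
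\end{thm}

Since $L$ is $3$-connected, it is exact and spin and has vanishing Maslov class. The manifold $P$ is obtained from the standard ball by attaching two critical handles, so $\pi_2(P,L)=0$. Thus, none of the usual topological hypotheses of Floer theory restores a positive answer.

Theorem~\ref{thm:main} is a special case of a realization theorem. Write $C_+$ for a space $C$ with a disjoint base point, and $\Sigma C$ for its unreduced suspension. We say that a diffeomorphism $\phi$ of $C$ is \dfn{$r$-stably trivial} if the self-map $\id \wedge \phi_+$ of $S^r \wedge C_+$ is homotopic to the identity.

\begin{thm} \label{thm:realize}
Let $C$ be a closed connected manifold of dimension $c$, let $k \geq 3$, and let $n \geq 2(c+k)+2$. There are a Weinstein manifold $P$ of dimension $2n$, a closed simply connected Lagrangian $L \subset P$, and an $(n-c-1)$-connected map $\gamma: L \to \Sigma C$ with the following property. For every $(k-1)$-stably trivial diffeomorphism $\phi$ of $C$, there is a Hamiltonian diffeomorphism $\psi$ of $P$ with
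$$\psi(L) = L \quad \text{and} \quad \gamma \circ \psi|_L \simeq \Sigma\phi \circ \gamma.$$
\end{thm}

Because $\dim \Sigma C \leq n-c-1$, the map $\gamma$ has a section up to homotopy. Hence $\psi|_L$ is homotopically nontrivial whenever $\Sigma \phi$ is. Any diffeomorphism that survives one suspension but not all of them therefore yields a counterexample. In particular, the phenomenon is not special to the prime $2$.

\begin{thm} \label{thm:primes}
For every odd prime $p$ and every $n \geq 8p+8$, there is a closed $3$-connected Lagrangian $L$ in a Weinstein manifold of dimension $2n$ with a Hamiltonian monodromy whose action on $\pi_{4p-2}(L)$ has order $p$.
\end{thm}

The Lagrangians in our construction move only inside the ball, so we also obtain a statement about fillings.

\begin{cor} \label{cor:filling}
For every $n \geq 28$, there is a Legendrian link of two standard unknots in the standard contact $S^{2n-1}$ and a loop of simply connected Lagrangian fillings of it in $B^{2n}$, constant near the boundary, whose monodromy acts nontrivially on $\pi_8$.
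\end{cor}

\subsection{Interactions with the Seidel Isomorphism}

The method has a parallel in Sabloff and Traynor's proof of the Seidel isomorphism for generating families \cite[Theorem 1.5]{st}. They associate to a Lagrangian filling a difference function. The filling appears as a Morse--Bott critical manifold of this function, while the relevant pair of sublevel sets can also be computed from the Legendrian boundary. Comparing the two descriptions determines the homology of the filling. Tanaka and Traynor \cite{tt} later used the same comparison to determine a stable homotopy type.

What the sublevel sets record is a Thom space of the critical manifold. Our observation is that, in high dimensions, they record nothing more. We work with the simplest difference functions, those of a Lagrangian with two graphical sheets. The argument of \cite{st} shows that a loop of such functions with fixed behavior at infinity induces a stably trivial diffeomorphism of the critical manifold $C$ (Proposition~\ref{prop:obstruction}). We prove that, conversely, every stably trivial diffeomorphism arises from such a loop (Proposition~\ref{prop:loop}). Lagrangian surgery along $C$ then produces an embedded Lagrangian that resembles the \emph{single} suspension of $C$, and so retains information that the Thom space has lost.

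Several ingredients are borrowed. Lagrangian surgery was developed by Polterovich \cite{polterovich} and, for clean intersections, by Mak and Wu \cite{mw}. The use of $h$-cobordism and pseudoisotopy theory in the study of generating families goes back to Eliashberg and Gromov \cite{eg}. The recent counterexample to the nearby Lagrangian conjecture \cite{openai} also draws on that theory. It concerns cotangent bundles, where our phenomenon cannot occur, and we do not use it.

\subsection{Open Questions}

Our construction leaves the following cases untouched.
\begin{enumerate}
\item The bound $n \geq 28$ comes from general position and from the choice of example. What is the smallest dimension in which Theorem~\ref{thm:main} holds?
\item Can a Hamiltonian monodromy of an exact Lagrangian induce a nontrivial outer automorphism of the fundamental group?
\item Are there examples in closed symplectically aspherical manifolds?
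\end{enumerate}

\subsection{Plan of the Paper}

Section~\ref{sec:background} introduces the difference functions that we use and records the necessary differential topology. In Section~\ref{sec:lagrangians}, we turn loops of difference functions into Hamiltonian monodromies. In Section~\ref{sec:loops}, we construct the loops and prove Theorem~\ref{thm:realize}. Section~\ref{sec:examples} supplies the diffeomorphisms that prove the remaining results.

\section{Difference Function Background}
\label{sec:background}

\subsection{Basic Definitions and Properties}

A smooth function $h: \rr^n \to \rr$ determines a Lagrangian with two sheets in $T^*\rr^n$: the zero section and the graph of $dh$. We regard the pair $(0,h)$ as a generating family whose fiber has two points, and $h$ as its difference function. The sheets meet at the critical points of $h$.

We first fix the behavior at infinity. Let $g_0: S^{n-1} \to \rr$ be a smooth function that has no critical values in $[-1,1]$ and takes values on both sides of this interval. Define
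$$g(x) = |x|^2 g_0(x/|x|), \qquad g(0)=0.$$
Euler's identity $x \cdot \nabla g = 2g$ shows that $g$ has no critical points in $\rr^n \setminus \{0\}$. The set
$$X = \{ x \in \rr^n : |x| \leq 1 \text{ and } |g(x)| \leq 1\}$$
is a compact manifold with corners. It is star-shaped, and hence contractible. Its faces are
$$\partial_\pm X = X \cap \{g = \pm 1\} \quad \text{and} \quad \partial_0 X = X \cap S^{n-1}.$$
Radial projection identifies $\partial_- X$ with $\{g_0 \leq -1\}$ and $\partial_+ X$ with $\{g_0 \geq 1\}$. The function $g$ restricts to a submersion of the \dfn{side} $\partial_0 X$ onto $[-1,1]$.

We next fix the behavior near the critical set. Let $C$ be a closed connected manifold of dimension $c$, and let $\nu \to C$ be a Euclidean vector bundle of rank $n-c-k$. Write the points of the bundle $E = \rr^k \times \nu$ over $C$ as $w=(u,v)$, and set
$$Q(u,v) = |v|^2 - |u|^2, \qquad U = \{ w \in E : |w| \leq 2\epsilon \},$$
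where $\epsilon>0$ is a constant. We identify $C$ with the zero section of $E$. A \dfn{lift} of a diffeomorphism $\phi$ of $C$ is a map $\tau = \id \times \hat\phi: E \to E$, where $\hat\phi$ is an isometric bundle automorphism of $\nu$ covering $\phi$.

\begin{defn} \label{defn:marked}
A \dfn{marked difference function} is a pair $(h,j)$, consisting of a smooth function $h: \rr^n \to \rr$ and an embedding $j: U \to \Int X$, such that
\begin{enumerate}
\item $h = g$ outside $X$,
\item $h \circ j = Q$, and
\item the critical set of $h$ is $j(C)$.
\end{enumerate}
A \dfn{loop with monodromy $\phi$} is a smooth path $(h_t,j_t)$, $t \in [0,1]$, of marked difference functions with $h_1=h_0$ and $j_1 = j_0 \circ \tau$ for some lift $\tau$ of $\phi$.
\end{defn}

The comparison of sublevel sets in \cite{st} takes the following form here. We will not need it for the main theorems, but it explains their hypothesis.

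\begin{prop} \label{prop:obstruction}
The monodromy of any loop is $k$-stably trivial.
\end{prop}

\begin{proof}
For large $\Omega$, the sublevel set $Z=\{h_t \leq -\Omega\}$ equals $\{g \leq -\Omega\}$, and so is independent of $t$. Choose gradient-like vector fields $\xi_t$ for $h_t$, with $\xi_1=\xi_0$, that equal $(-u,v)$ in the coordinates $j_t$ and equal $\nabla g$ outside a compact set. They are complete and bounded away from zero at infinity. The descending disks of $j_t(C)$, cut off at the level $-\Omega$, define a continuous family of maps
$$a_t: S^k \wedge C_+ \to \rr^n/Z.$$
These are homotopy equivalences by Morse--Bott theory. Since $a_0 \simeq a_1 = a_0 \circ (\id \wedge \phi_+)$, the claim follows.
\end{proof}

\subsection{Tools from Differential Topology}

We use isotopy extension and the uniqueness of collars and of closed tubular neighborhoods without further comment; see \cite{hirsch, wall}. We also use Whitney's general position theorem. If $N$ is compact and $n \geq 2\dim N+2$, then every map $(N,\partial N) \to (X,\partial_- X)$ is homotopic to a neat embedding that avoids the other faces, and two such embeddings that are homotopic as maps of pairs are isotopic.

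The two deeper inputs are the following theorems.

\begin{thm}[Smale \cite{smale}; see also \cite{milnor, wall}] \label{thm:smale}
Let $W$ be a compact cobordism of dimension at least $6$ between manifolds with boundary $V_0$ and $V_1$, and suppose that the side of $W$ is a product. If $W$, $V_0$, and $V_1$ are simply connected and $H_*(W,V_0)=0$, then the product structure on the side extends to a diffeomorphism $W \cong V_0 \times [0,1]$.
\end{thm}

\begin{thm}[Cerf \cite{cerf}; see also \cite{hw}] \label{thm:cerf}
Let $V$ be a compact simply connected manifold of dimension at least $7$, possibly with boundary. Every diffeomorphism of $V \times [0,1]$ that is the identity near $(V \times \{0\}) \cup (\partial V \times [0,1])$ is isotopic to the identity through such diffeomorphisms.
\end{thm}

\section{Lagrangians from Difference Functions}
\label{sec:lagrangians}

In this section, we associate a closed Lagrangian to a marked difference function, and a Hamiltonian monodromy to a loop.

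\subsection{Surgery along the Critical Manifold}

We need a model for the surgery that is invariant under lifts, so we write one down explicitly. Fix a smooth embedded curve $s \mapsto (a(s),b(s))$, $s \in [0,1]$, with $a,b \geq 0$ and
\begin{itemize}
\item $(a,b) = (\epsilon - s, 0)$ near $s=0$,
\item $(a,b) = (0, \epsilon-1+s)$ near $s=1$, and
\item $0 < a+b < \epsilon$ for $0<s<1$.
\end{itemize}
Let $\pi: S(E) \to C$ be the unit sphere bundle of $E$, with points $\theta = (\theta_-,\theta_+)$. Define the \dfn{neck} $N: [0,1] \times S(E) \to T^*E$ by letting $N(s,\theta)$ be the covector
\begin{equation} \label{eqn:neck}
2b\,\langle \theta_-, du\rangle + \frac{b}{a+b}\, d|v|^2 \quad \text{at the point} \quad w= \bigl((a-b)\theta_-, (a+b)\theta_+\bigr).
\end{equation}
Since $u$ and $|v|^2$ are globally defined on $E$, this formula involves no choice of connection.

\begin{lem} \label{lem:neck}
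The map $N$ is a Lagrangian embedding, and its interior lies over $\{|w|<\epsilon\}$. Near $s=0$ it parametrizes part of the zero section, and near $s=1$ it parametrizes part of the graph of $dQ$. For every lift $\tau$, the induced symplectomorphism of $T^*E$ sends $N(s,\theta)$ to $N(s,\tau\theta)$.
\end{lem}

\begin{proof}
The restriction of the covector (\ref{eqn:neck}) to the fiber of $E$ is $2b\theta$. Subtracting $(-b\theta_-,b\theta_+)$ from $w$ gives $a\theta$. Thus, $(a\theta,b\theta) \in E \oplus E$ is a smooth function of $N(s,\theta)$. Since $(s,\theta) \mapsto (a\theta,b\theta)$ is an embedding, so is $N$.

Set $\kappa = |\theta_+|^2-|\theta_-|^2$, so that $d|\theta_\pm|^2 = \pm \frac12 d\kappa$. The tautological $1$-form pulls back to
\begin{align*}
&2b|\theta_-|^2(da-db) + b(a-b)\,d|\theta_-|^2 + 2b|\theta_+|^2(da+db) + b(a+b)\,d|\theta_+|^2 \\
&\qquad = 2b\,da + d(b^2\kappa).
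\end{align*}
This form is closed because $a$ and $b$ depend only on $s$. Since the domain of $N$ has dimension $n$, its image is Lagrangian.

We have $|w| \leq a+b$. When $b=0$, the covector vanishes. When $a=0$, we have $u=-b\theta_-$, and the covector is $-2\langle u,du\rangle + d|v|^2 = dQ$. The last claim holds because $\tau$ preserves $u$ and $|v|^2$.
\end{proof}

Given a marked difference function $(h,j)$, use $j$ to regard $T^*U$ as a subset of $T^*\rr^n$. Remove from the zero section and from the graph of $dh$ the parts that lie over $\{|w|<\epsilon\}$, and insert the neck. The two sheets meet only along $j(C)$, so Lemma~\ref{lem:neck} shows that the result is an embedded Lagrangian
$$\lag(h,j) \subset T^*\rr^n = \rr^{2n}.$$
It comes with a \dfn{collapse map}
$$\gamma(h,j): \lag(h,j) \to \Sigma C$$
that sends $N(s,\theta)$ to $[s,\pi(\theta)]$ and sends what remains of the two sheets to the two cone points. Both the Lagrangian and its collapse map vary continuously along a path of marked difference functions. The last claim of Lemma~\ref{lem:neck} shows that, for a lift $\tau$ of $\phi$,
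\begin{equation} \label{eqn:remark}
\lag(h,j \circ \tau) = \lag(h,j) \quad \text{and} \quad \gamma(h,j) = \Sigma\phi \circ \gamma(h,j\circ\tau).
\end{equation}

\subsection{Closed Lagrangians and their Monodromy}

Outside a compact set, $\lag(h,j)$ agrees with the union $\Gamma$ of the zero section and the graph of $dg$. Since $dg$ is homogeneous of degree one and does not vanish away from the origin, $\Gamma$ is the cone over two disjoint Legendrian spheres in the standard contact $S^{2n-1}$. The first is the standard unknot. The graphs of $s\,dg$, $s \in [0,1]$, provide a Legendrian isotopy from the first to the second.

Fix $(h,j)$, and choose $R$ so large that the parts of $\Gamma$, of the graph of $dh$, and of $\lag(h,j)$ over $X$ lie in the ball of radius $R/2$. Let $B$ be the ball of radius $R$, and let $\leg = \Gamma \cap \partial B$. Attach a critical Weinstein handle \cite{weinstein} to $B$ along each component of $\leg$, and let $P$ be the completion of the resulting Weinstein domain.

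We say that a Lagrangian in $\rr^{2n}$ \dfn{fits} if it agrees with $\Gamma$ outside the ball of radius $R/2$. The part in $B$ of such a Lagrangian joins smoothly with the cores of the two handles to form a closed Lagrangian in $P$. Let $L \subset P$ be the one obtained from $\lag(h,j)$. Extend $\gamma(h,j)$ to a map $\gamma: L \to \Sigma C$ that is constant on each core.

\begin{lem} \label{lem:connected}
If $n-c \geq 3$, then $\gamma$ is $(n-c-1)$-connected, and $L$ is simply connected.
\end{lem}

\begin{proof}
Set $d=n-c$. Each of the two sheets meets $B$ in a disk, which is closed up by a core to a homotopy $n$-sphere. Let $L_1$ and $L_2$ be the complements in these spheres of the open tubular neighborhood $\{|w|<\epsilon\}$ of $C$. Then $\gamma$ is the map of double mapping cylinders induced by a map of diagrams
$$\bigl(L_1 \leftarrow S(E) \rightarrow L_2\bigr) \longrightarrow \bigl(\ast \leftarrow C \rightarrow \ast\bigr).$$
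Since $C$ has codimension $d$, each $L_i$ is $(d-2)$-connected, so the map $L_i \to \ast$ is $(d-1)$-connected. The map $S(E) \to C$ has fiber $S^{d-1}$, so it is also $(d-1)$-connected. The induced map of homotopy pushouts is therefore $(d-1)$-connected. Finally, $\Sigma C$ is simply connected because $C$ is connected.
\end{proof}

\begin{prop} \label{prop:monodromy}
Suppose that $n-c\geq 3$. If there is a loop with monodromy $\phi$ that starts at $(h,j)$, then there is a Hamiltonian diffeomorphism $\psi$ of $P$ with $\psi(L)=L$ and $\gamma \circ \psi|_L \simeq \Sigma\phi\circ\gamma$.
\end{prop}

\begin{proof}
Let $(h_t,j_t)$ be the loop, and write $\lag_t = \lag(h_t,j_t)$. By (\ref{eqn:remark}), we have $\lag_1=\lag_0$. The Lagrangians $\lag_t$ may not fit, but they all agree with $\Gamma$ outside a single compact set. Hence, there is a $\sigma \in (0,1]$ for which all of the dilates $\sigma \lag_t$ fit. Shrink $\lag_0$ to $\sigma\lag_0$, follow the loop $\sigma\lag_t$, and then expand back to $\lag_0$. Every Lagrangian along this path fits.

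Adding the cores and reparametrizing, we obtain a smooth loop $L_t$ of closed Lagrangians in $P$, with $L_0=L_1=L$. The dilated collapse maps form a continuous family $\gamma_t: L_t \to \Sigma C$. By (\ref{eqn:remark}), they satisfy
$$\gamma_0 = \gamma = \Sigma\phi \circ \gamma_1.$$

Lemma~\ref{lem:connected} gives $H^1(L;\rr)=0$. The Lagrangian isotopy $L_t$ is therefore exact, and there is a compactly supported Hamiltonian isotopy $\psi_t$ with $\psi_t(L)=L_t$. The maps $\gamma_t \circ \psi_t|_L$ form a homotopy from $\gamma$ to $\gamma_1 \circ \psi_1|_L$. We conclude that
$$\gamma \circ \psi_1|_L = \Sigma\phi \circ \gamma_1 \circ \psi_1|_L \simeq \Sigma\phi\circ\gamma,$$
so we may take $\psi=\psi_1$.
\end{proof}

\section{Loops of Difference Functions}
\label{sec:loops}

Throughout this section, $C$ is a closed connected manifold of dimension $c$, $k \geq 3$, and $n \geq 2(c+k)+2$. We will prove the following converse to Proposition~\ref{prop:obstruction}, at the cost of one suspension.

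\begin{prop} \label{prop:loop}
There are choices of $g$, $\nu$, and $\epsilon$, and a marked difference function $(h,j)$, such that every $(k-1)$-stably trivial diffeomorphism of $C$ is the monodromy of a loop starting at $(h,j)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:realize}]
Construct $P$, $L$, and $\gamma$ from the function given by Proposition~\ref{prop:loop}, and apply Lemma~\ref{lem:connected} and Proposition~\ref{prop:monodromy}.
\end{proof}

The proof of Proposition~\ref{prop:loop} has two parts. First, we present $X$ as a collar of $\partial_-X$ with a family of $k$-handles attached, indexed by $C$. Second, we use the stable triviality of $\phi$ to slide this family back to itself with its members permuted by $\phi$. Cerf's theorem allows the rest of the function to follow the slide.

\subsection{Sliding a Family of Handles}

We begin by choosing $g$. The space
$$Y = S^{k-1} \wedge C_+ = (S^{k-1} \times C)/(\{\ast\} \times C)$$
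is homotopy equivalent to a finite simplicial complex of dimension $c+k-1$. Embed this complex in $S^{n-1}$, and let $A$ be a smooth regular neighborhood of it. Choose $g_0$ so that $\{g_0 \leq -1\} = A$ and $g_0^{-1}[-1,1]$ is an exterior collar of $A$ without critical points. The complex has codimension $n-c-k \geq 3$, so its complement is simply connected. We obtain:
\begin{equation} \label{eqn:faces}
\partial_- X \simeq Y \quad \text{and} \quad \partial_+X \text{ is simply connected.}
\end{equation}
Let $q: S^{k-1} \times C \to \partial_- X$ be the quotient map to $Y$ followed by the homotopy equivalence in (\ref{eqn:faces}).

For a bundle $\nu$ and a constant $0<\delta<\frac12$, our model for the family of handles is
$$M = \{ (u,v) \in E : |v| \leq \delta \text{ and } Q(u,v) \geq -1 \}.$$
Its \dfn{core} is $D = \{v=0\} \cap M = D^k \times C$. Every lift $\tau$ preserves $M$, the function $Q$, and the vector field $(-u,v)$. We call a diffeomorphism of $X$ \dfn{admissible} if it preserves each face and is the identity near $\partial_0X$. An \dfn{admissible isotopy} is a path of such diffeomorphisms that fix a common neighborhood of $\partial_0X$.

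Proposition~\ref{prop:loop} will follow from four lemmas, which we prove in Subsection~\ref{ssec:proofs}.

\begin{lem} \label{lem:handle}
For suitable $\nu$ and $\delta$, there are an embedding $M \subset X$, a smooth function $h: X \to [-1,1]$, and a vector field $\xi$ on $X$ such that:
\begin{enumerate}
\item $h=g$ near $\partial X$, $h^{-1}(\pm 1) = \partial_\pm X$, and $\xi$ is tangent to $\partial_0 X$;
\item $M$ is a closed tubular neighborhood of the neat submanifold $D$, it meets $\partial X$ exactly along $\{Q=-1\} \subset \Int \partial_-X$, and on $M$ we have $h=Q$ and $\xi = (-u,v)$;
\item $\xi h>0$ on $X \setminus C$; and
\item the inclusion of $\partial D$ into $\partial_-X$ is homotopic to $q$.
\end{enumerate}
\end{lem}

We fix these data for the remaining lemmas.

\begin{lem} \label{lem:slide}
If $\phi$ is $(k-1)$-stably trivial, then there are a lift $\tau$ of $\phi$ and an admissible isotopy $\chi_t$ with $\chi_0=\id$ and $\chi_1|_M = \tau$.
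\end{lem}

\begin{lem} \label{lem:symmetry}
If $\chi$ is an admissible diffeomorphism that restricts to a lift $\tau$ on $M$, then there is an admissible diffeomorphism $\Theta$ with $h \circ \Theta = h$ that agrees with $\chi$ on $\partial_-X \cup M$.
\end{lem}

\begin{lem} \label{lem:straighten}
An admissible diffeomorphism that is the identity on $\partial_- X \cup M$ is admissibly isotopic to the identity.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:loop}]
Extend $h$ by $g$ to all of $\rr^n$. Set $\epsilon = \delta/2$, so that $U \subset M \cap \Int X$, and let $j$ be the inclusion of $U$. Then $(h,j)$ is a marked difference function.

Let $\phi$ be $(k-1)$-stably trivial. Take $\tau$ and $\chi_t$ from Lemma~\ref{lem:slide}, and apply Lemma~\ref{lem:symmetry} to $\chi_1$ to obtain $\Theta$. By Lemma~\ref{lem:straighten}, there is an admissible isotopy $\Psi_t$ from the identity to $\chi_1^{-1} \circ \Theta$. Thus, $\Theta_t = \chi_t \circ \Psi_t$ is an admissible isotopy from the identity to $\Theta$. Define
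$$f_t = h \circ \Theta_t^{-1}: X \to [-1,1] \quad \text{and} \quad j_t = \Theta_t \circ j.$$
We have $f_0=f_1=h$ and $j_1 = j \circ \tau$. Moreover, $f_t \circ j_t = Q$, and the critical set of $f_t$ is $j_t(C)$.

The functions $f_t$ agree with $g$ near $\partial_0X$ and on $\partial_\pm X$. It remains to make them agree with $g$ \emph{near} $\partial_\pm X$. There, let $r = 1-|g|$, and let $\zeta$ be the radial vector field with $\zeta g=1$. The faces $\partial_\pm X$ are the regular extreme level sets of both $f_t$ and $g$. Hence there are positive constants $r_0$, $K$, and $\lambda \leq 1$ such that, for all $t$,
$$\zeta f_t \geq \lambda \quad \text{and} \quad |f_t - g| \leq Kr \quad \text{on } \{r \leq r_0\}.$$
After decreasing $r_0$, we may assume that the region $\{r \leq r_0\}$ misses every $j_t(U)$ and that $h=g$ on it.

Choose a cutoff function $\rho(r) \in [0,1]$ that equals $1$ near $0$, vanishes for $r \geq r_0$, and satisfies $|r\rho'(r)| \leq \lambda/2K$. Such a function exists because $\int_0^{r_0} dr/r$ diverges. Set
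$$h_t = (1-\rho)f_t + \rho g$$
on $X$, and set $h_t=g$ outside $X$. On $\{r \leq r_0\}$, we have
$$\zeta h_t \geq \lambda - Kr|\rho'(r)| \geq \lambda/2,$$
so no critical points have been created. Since $h_0=h_1=h$, the path $(h_t,j_t)$ is a loop with monodromy $\phi$.
\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:handle}--\ref{lem:straighten}}
\label{ssec:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:handle}]
Since $X$ is contractible, $q$ extends to a map of pairs $(D,\partial D) \to (X,\partial_-X)$. By general position, this map is homotopic to a neat embedding $e$. The union $\partial_-X \cup e(D)$ is contractible, since it is homotopy equivalent to
$$Y \cup_{S^{k-1} \times C} (D^k \times C) = (D^k \times C)/(\{\ast\} \times C) = D^k \wedge C_+.$$

The normal bundle of $e$ is pulled back from a Euclidean bundle $\nu$ over $C$. A tubular neighborhood of $e(D)$ therefore restricts to an embedding of $S^{k-1} \times D(\nu)$ in $\partial_-X$, where $D(\nu)$ is the disk bundle. The construction of an elementary cobordism from an attaching map \cite[Theorem 3.12]{milnor} is equivariant under $O(k) \times O(n-c-k)$, so it may be carried out fiberwise over $C$. Stopping at the level $\frac12$, we obtain a cobordism $X'$ that starts at $\partial_-X$, together with a function $h': X' \to [-1,\frac12]$ and a gradient-like vector field $\xi'$. These are products near the side of $X'$, and the critical set of $h'$ is $C$. For small $\delta$, the cobordism $X'$ contains a copy of $M$ on which $h'=Q$ and $\xi'=(-u,v)$.

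As a manifold, $X'$ is a collar of $\partial_-X$ with $D^k \times D(\nu)$ attached. We may thus identify it with a neighborhood of $\partial_-X \cup e(D)$ in $X$, by an embedding that is the identity on $\partial_-X$ and equals $e$ on the core. Since $g$ is a submersion along $\partial_0X$, we may stretch this neighborhood near $\partial_0 X$ so that $h'=g$ there. Let $W$ be the closure of $X \setminus X'$, and let $V = X' \cap W$.

We claim that $W$, viewed as a cobordism from $V$ to $\partial_+X$, satisfies the hypotheses of Theorem~\ref{thm:smale}. Its side is a product by means of $g$. Both $X'$ and $X$ are contractible, so
$$H_*(W,V) \cong H_*(X,X')=0.$$
The flow of $\xi'$ deformation retracts $X' \setminus e(D)$ onto $V$, and hence $X \setminus e(D)$ onto $W$. Since $e(D)$ has codimension at least $3$, both $V$ and $W$ are simply connected. The face $\partial_+X$ is simply connected by (\ref{eqn:faces}). This proves the claim.

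Using the product structure on $W$, we extend $h'$ to a function $h: X \to [-1,1]$ that has no critical points in $W$, equals $g$ near $\partial_0X$, and satisfies $h^{-1}(1)=\partial_+X$. We extend $\xi'$ to a gradient-like vector field $\xi$ that is tangent to $\partial_0X$. Finally, by the uniqueness of collars, we may move all of these data by an admissible diffeomorphism that fixes $\partial X$ pointwise, so as to arrange that $h=g$ near $\partial_\pm X$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:slide}]
Let $e: D \to X$ be the inclusion. The quotient map $S^{k-1} \times C \to Y$ intertwines $\id \times \phi$ with $\id \wedge \phi_+$, and the latter map is homotopic to the identity by hypothesis. Hence $q \circ (\id \times \phi) \simeq q$. By part (4) of Lemma~\ref{lem:handle}, the restrictions of $e$ and $e \circ (\id \times \phi)$ to $\partial D$ are homotopic as maps to $\partial_-X$. Since $X$ is contractible, the homotopy extends to a homotopy of maps of pairs from $e$ to $e \circ (\id \times \phi)$.

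Since $n \geq 2\dim D+2$, these two neat embeddings are isotopic. Isotopy extension yields an admissible isotopy $\chi_t$ with $\chi_0=\id$ and $\chi_1|_D = \id \times \phi$.

Identify $M$ with the product of $D^k$ and the disk bundle of radius $\delta$ in $\nu$ by
$$(u,v) \mapsto \bigl(u/\sqrt{1+|v|^2},\, v\bigr).$$
This identification commutes with lifts. By the uniqueness of closed tubular neighborhoods, we may prolong $\chi_t$ so that, in the new coordinates,
$$\chi_1(u,v) = (u, \hat\phi_u(v)) \quad \text{on } M.$$
Here, $\hat\phi_u$ is a smooth family of isometric automorphisms of $\nu$ covering $\phi$. The maps $(u,v) \mapsto (u,\hat\phi_{su}(v))$, with $s$ decreasing from $1$ to $0$, form an isotopy from $\chi_1|_M$ to the lift $\tau = \id \times \hat\phi_0$. One more application of isotopy extension finishes the proof.
\end{proof}

For the last two proofs, note that a trajectory of $\xi$ converges to $C$ in forward time exactly when it lies in $D$. Every other trajectory reaches $\partial_+X$.

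\begin{proof}[Proof of Lemma~\ref{lem:symmetry}]
Let $G \subset X$ be the set of points whose trajectories converge to $C$ in backward time. It contains $C$, and it meets $M$ in $\{u=0\}$. A point $x \notin G$ flows backward to a point $x_- \in \partial_-X$. Define $\Theta(x)$ to be the point at the level $h(x)$ on the trajectory through $\chi(x_-)$.

Such a point exists. Indeed, a trajectory starting in $\partial_-X$ meets exactly the levels in $[-1,0)$ if it starts in $\partial D$, and it meets all levels otherwise; moreover, $\chi$ preserves $\partial D$. Thus, $\Theta$ is a smooth map of $X \setminus G$ that preserves $h$, carries trajectories to trajectories, and agrees with $\chi$ on $\partial_-X$.

The backward trajectory of a point of $M \setminus G$ stays in $M$, since $|v|$ does not increase along it. Because $\tau$ preserves $h$ and $\xi$ on $M$, we have $\Theta=\tau$ on $M \setminus G$. We extend $\Theta$ over $M \cap G$ by $\tau$.

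Now let $x \in G \setminus C$. All points near $x$ can be moved along their trajectories into the interior of $M$, to a fixed small positive level. Off $G$, the map $\Theta$ is given near $x$ by flowing to that level, applying $\tau$, and flowing back to the original level. This formula extends $\Theta$ smoothly across $G$. The same construction applied to $\chi^{-1}$ gives an inverse, so $\Theta$ is a diffeomorphism.

Finally, the trajectories that start near the boundary of $\partial_-X$ fill a neighborhood of $\partial_0X$, and $\chi$ fixes their starting points. Hence $\Theta$ is the identity on this neighborhood, and so is admissible.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:straighten}]
Let $\Psi$ be the diffeomorphism, and set $T = \partial_-X \cup D$. The map $\Psi$ is the identity on $\partial_-X$ and near $D \cup \partial_0X$. By the uniqueness of collars, we may assume after an admissible isotopy that it is the identity near $T \cup \partial_0X$.

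Multiply $\xi$ by a smooth nonnegative function that vanishes exactly on $T$. The flow of the resulting vector field is defined for all negative times, is tangent to $\partial_0X$, and carries every point of $X \setminus T$ to $\partial_+X$ in finite time. It therefore defines a diffeomorphism
$$X \setminus T \cong \partial_+X \times (-\infty,0].$$
Under this identification, $\Psi$ has compact support, which is disjoint from the side. Hence, for large $S$, it is a diffeomorphism of $\partial_+X \times [-S,0]$ that is the identity near the bottom and the side. Since $\partial_+X$ is simply connected and has dimension $n-1 \geq 7$, Theorem~\ref{thm:cerf} provides an isotopy from $\Psi$ to the identity through such diffeomorphisms. Extending it by the identity gives an admissible isotopy of $X$.
\end{proof}

\section{Examples}
\label{sec:examples}

It remains to find diffeomorphisms that survive one suspension but not two. We build them from the homotopy groups of $S^3$.

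\subsection{Twists by Unit Quaternions}

View $S^3$ as the group of unit quaternions. Given a smooth based map $\beta: S^m \to S^3$ with $m \geq 3$, define a diffeomorphism of $C = S^m \times S^3$ by
$$\phi_\beta(x,y) = (x, \beta(x)y).$$
We also write $\beta$ for the class of this map in $\pi_m(S^3)$.

\begin{lem} \label{lem:twist-trivial}
If $\Sigma^2\beta=0$ in $\pi_{m+2}(S^5)$, then $\phi_\beta$ is $2$-stably trivial.
\end{lem}

\begin{proof}
For a based CW complex $Z$, the pinch map of $S^2$ induces a homotopy equivalence
$$S^2 \wedge Z_+ \to S^2 \vee (S^2 \wedge Z)$$
that is natural in $Z$. It identifies $\id \wedge \beta_+$ with $\id \vee \Sigma^2\beta$. Consequently, $\id \wedge \beta_+$ is based homotopic to $\id \wedge \beta^0_+$, where $\beta^0$ is the constant map to $1 \in S^3$.

The map $(\phi_\beta)_+$ factors as
$$S^m_+ \wedge S^3_+ \longrightarrow S^m_+ \wedge S^m_+ \wedge S^3_+ \xrightarrow{\ \id \wedge \beta_+ \wedge \id\ } S^m_+ \wedge S^3_+ \wedge S^3_+ \longrightarrow S^m_+ \wedge S^3_+,$$
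where the first map is induced by the diagonal and the last by multiplication. After smashing with $S^2$, we may replace $\beta$ by $\beta^0$ in the middle map without changing the homotopy class. The composition then becomes the identity.
\end{proof}

\begin{lem} \label{lem:twist-order}
The order of the automorphism $(\Sigma\phi_\beta)_*$ of $\pi_{m+1}(\Sigma C)$ equals the order of $\beta$ in $\pi_m(S^3)$.
\end{lem}

\begin{proof}
We have $\phi_\beta^{\,r} = \phi_{\beta^r}$, and the pointwise power $\beta^r$ represents $r\beta$. If $r\beta=0$, then $\phi_\beta^{\,r}$ is homotopic to the identity.

Conversely, let $\iota: S^m \to C$ be the map $x \mapsto (x,1)$, and let $\operatorname{pr}: C \to S^3$ be the projection. The map $\operatorname{pr} \circ \iota$ is constant, while $\operatorname{pr} \circ \phi_\beta^{\,r} \circ \iota = \beta^r$. If $(\Sigma\phi_\beta)_*^r$ fixes the class of $\Sigma\iota$, it follows that $\Sigma(r\beta)=0$ in $\pi_{m+1}(S^4)$. The suspension homomorphism $\pi_m(S^3) \to \pi_{m+1}(S^4)$ is injective, since the group $S^3$ is a homotopy retract of $\Omega\Sigma S^3$. Hence $r\beta=0$.
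\end{proof}

\begin{prop} \label{prop:examples}
Suppose that $\beta \in \pi_m(S^3)$ has order $r$ and satisfies $\Sigma^2\beta=0$. For every $n \geq 2m+14$, there is a closed $3$-connected Lagrangian $L$ in a Weinstein manifold of dimension $2n$ with a Hamiltonian monodromy whose action on $\pi_{m+1}(L)$ has order $r$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:twist-trivial}, Theorem~\ref{thm:realize} applies to $\phi_\beta$ with $c=m+3$ and $k=3$. The map $\gamma$ is at least $(m+10)$-connected, so it induces isomorphisms on $\pi_i$ for $i \leq m+1$. Since $\Sigma C$ is $3$-connected, so is $L$. The isomorphism $\gamma_*$ conjugates the action of $\psi|_L$ on $\pi_{m+1}(L)$ to $(\Sigma\phi_\beta)_*$, which has order $r$ by Lemma~\ref{lem:twist-order}.
\end{proof}

\subsection{Monodromies of Prime Order}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In the notation of Toda \cite[Chapter V]{toda}, the group $\pi_7(S^3) \cong \zz_2$ is generated by $\beta=\nu' \circ \eta_6$, and $\Sigma^2\nu' = 2\nu_5$. Since $\eta_8$ is a suspension and has order $2$, we obtain
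$$\Sigma^2\beta = (2\nu_5) \circ \eta_8 = \nu_5 \circ (2\eta_8) = 0.$$
Now apply Proposition~\ref{prop:examples} with $m=7$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:primes}]
For an odd prime $p$, the $p$-primary part of $\pi_{4p-3}(S^3)$ is $\zz_p$, while that of $\pi_{4p-1}(S^5)$ vanishes \cite[Theorem 13.4]{toda}. Thus, an element $\beta \in \pi_{4p-3}(S^3)$ of order $p$ satisfies $\Sigma^2\beta=0$. Apply Proposition~\ref{prop:examples} with $m=4p-3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:filling}]
For the example of Theorem~\ref{thm:main}, consider the loop $L_t$ from the proof of Proposition~\ref{prop:monodromy}. The intersections $L_t \cap B$ form a loop of fillings of $\leg$ that is constant near $\partial B$. Each component of $\leg$ is a standard unknot, as noted in Section~\ref{sec:lagrangians}. The filling $L \cap B$ is the complement of two open disks in $L$, so it is simply connected and has the same $\pi_8$ as $L$. Its monodromy, extended by the identity over these disks, is isotopic to $\psi|_L$, and therefore acts nontrivially on $\pi_8$.
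\end{proof}

\begin{thebibliography}{99}

\bibitem{asw} M. Augustynowicz, J. Smith, and J. Wornbard, \emph{Homological Lagrangian monodromy for some monotone tori}, arXiv:2201.10507.

\bibitem{cerf} J. Cerf, \emph{La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{39} (1970), 5--173.

\bibitem{eks} T. Ekholm, T. Kragh, and I. Smith, \emph{Lagrangian exotic spheres}, J. Topol. Anal. \textbf{8} (2016), 375--397.

\bibitem{eg} Y. Eliashberg and M. Gromov, \emph{Lagrangian intersection theory: finite-dimensional approach}, Geometry of differential equations, Amer. Math. Soc. Transl. Ser. 2, vol. 186, 1998, pp. 27--118.

\bibitem{hw} A. Hatcher and J. Wagoner, \emph{Pseudo-isotopies of compact manifolds}, Ast\'erisque \textbf{6} (1973).

\bibitem{hirsch} M. W. Hirsch, \emph{Differential topology}, Graduate Texts in Mathematics, vol. 33, Springer, 1976.

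\bibitem{hll} S. Hu, F. Lalonde, and R. Leclercq, \emph{Homological Lagrangian monodromy}, Geom. Topol. \textbf{15} (2011), 1617--1650.

\bibitem{mw} C. Y. Mak and W. Wu, \emph{Dehn twist exact sequences through Lagrangian cobordism}, Compos. Math. \textbf{154} (2018), 2485--2533.

\bibitem{milnor} J. Milnor, \emph{Lectures on the $h$-cobordism theorem}, Princeton University Press, 1965.

\bibitem{openai} OpenAI, \emph{A counterexample to the nearby Lagrangian conjecture}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{polterovich} L. Polterovich, \emph{The surgery of Lagrange submanifolds}, Geom. Funct. Anal. \textbf{1} (1991), 198--210.

\bibitem{porcelli} N. Porcelli, \emph{Families of relatively exact Lagrangians, free loop spaces and generalised homology}, Selecta Math. (N.S.) \textbf{30} (2024).

\bibitem{st} J. M. Sabloff and L. Traynor, \emph{Obstructions to Lagrangian cobordisms between Legendrians via generating families}, Algebr. Geom. Topol. \textbf{13} (2013), 2733--2797.

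\bibitem{smale} S. Smale, \emph{On the structure of manifolds}, Amer. J. Math. \textbf{84} (1962), 387--399.

\bibitem{tt} H. L. Tanaka and L. Traynor, \emph{A stable homotopy invariant for Legendrians with generating families}, arXiv:2408.01587.

\bibitem{toda} H. Toda, \emph{Composition methods in homotopy groups of spheres}, Annals of Mathematics Studies, vol. 49, Princeton University Press, 1962.

\bibitem{wall} C. T. C. Wall, \emph{Differential topology}, Cambridge Studies in Advanced Mathematics, vol. 156, Cambridge University Press, 2016.

\bibitem{weinstein} A. Weinstein, \emph{Contact surgery and symplectic handlebodies}, Hokkaido Math. J. \textbf{20} (1991), 241--251.

\bibitem{yau} M.-L. Yau, \emph{Monodromy and isotopy of monotone Lagrangian tori}, Math. Res. Lett. \textbf{16} (2009), 531--541.

\end{thebibliography}

\end{document}
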